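\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}[pro]{Lemma}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}
\def\A{\mathcal A}\def\cQ{\mathcal Q}\def\I{\mathcal I}
\def\T{\mathcal T}\def\M{\mathcal M}\def\cW{\mathcal W}
\def\u{\mathbf u}\def\v{\mathbf v}\def\G{\Gamma}\def\L{\Lambda}
\def\bz{\bar z}\def\r{\varrho}\def\wt{\operatorname{wt}}

\begin{document}
\title[Rational and integral Vassiliev invariants]{A linear gap between rational and integral Vassiliev invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Vassiliev invariants, torsion, branched covers, Vogel's algebra}

\begin{abstract}
We compare Vassiliev invariants of knots with rational and with finite coefficients. For every prime $p\ge5$ and all large $n$, we construct a knot that is detected by an invariant of degree at most $n$ with values in a cyclic $p$--group, but by no rational invariant of degree at most $(1+\frac1{4p})n$. Thus no bounded shift of the degree allows the rational theory to recover the integral one. The proof uses quantum invariants of $p$--fold branched covers and a universal relation among Jacobi diagrams.
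\end{abstract}
\maketitle

\section*{Introduction}

Let $F_n$ be the subgroup of the free abelian group on oriented knots spanned by singular knots with $n$ double points. Identifying two knots when their difference lies in $F_{n+1}$ gives a finitely generated abelian group $G_n$ under connected sum \cite{Go1,Ha1}. The Kontsevich integral describes $G_n\otimes\Q$ completely \cite{BN}. In this paper we ask how much of it is needed to recover $G_n$ itself.

\subsection{Rational and integral invariants}
Let $r(n)$ be the least $m$ such that any two knots with the same rational Vassiliev invariants of degree at most $m$ are equal in $G_n$. We put $r(n)=\infty$ if there is no such $m$.

A conjecture in the problem lists \cite[Problem 1.92(N)]{Ki} and \cite[Conjecture 2.1]{Oh} says that $F_n/F_{n+1}$ is torsion free. It would give $r(n)=n$ for $n\ge2$. Computations in low degree support it \cite{BN,Kn1}. Diagrams on two strands do have $2$--torsion, found by Dogolazky and Kneissler; see Stanford's comments in \cite[Section 2.1]{Oh}. Boavida de Brito and Horel \cite{BH} obtained a $p$--local analog of the Kontsevich integral in degrees at most $p+1$.

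Torsion by itself need not carry much new information. For example, the Rochlin invariant of homology spheres is a torsion invariant of clasper degree one, but it is a function of the Casson invariant, which has degree two. One could therefore hope that $r(n)-n$ is at least bounded. We show that it grows at least linearly.

\subsection{Results}

\begin{Thm}\label{main}
Let $p\ge5$ be a prime. For every sufficiently large $n$ there is a knot $K$ with the following properties.

(a) Every rational Vassiliev invariant of degree at most $(1+\frac1{4p})n$ takes the same value on $K$ and on the unknot.

(b) Some additive Vassiliev invariant of degree at most $n$, with values in a cyclic $p$--group, distinguishes $K$ from the unknot.
\end{Thm}

\begin{Cor}\label{cor}
We have $r(n)>21n/20$ for all large $n$. Moreover, for every prime $p\ge5$, the group $F_n/F_{n+1}$ has $p$--torsion for infinitely many $n$.
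\end{Cor}

We do not decide whether $r(n)$ is always finite, and our argument does not cover the primes $2$ and $3$.

\subsubsection{Ingredients}
We enlarge the module of knots by allowing knotted trivalent graphs, colored by the adjoint representation, in the knot complement. In the larger module we find an element whose Kontsevich integral vanishes in all degrees, while its lift to the $p$--fold branched cover is visible. Satellite operations then transfer a linearly growing part of this vanishing to knots.

The model for our element is Patureau-Mirand's element in the kernel of the hair map \cite{PM}. His construction uses Vogel's zero divisor. Ours uses a diagrammatic form of the cubic relation which Vogel \cite{Vo} found for simple Lie superalgebras; related calculations appear in \cite{Kn2,Ma}. Finite type invariants of branched covers were studied by Garoufalidis and Kricker \cite{GK}. The use of the $p$--adic closeness of $p$--th roots of unity to $1$ comes from Habiro \cite{Ha2}.

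\subsection{Plan of the paper}
Section 1 introduces the enlarged module, and Section 2 defines and estimates the branched cover invariant on it. In Section 3 we prove the relation among Jacobi diagrams. Section 4 constructs the invisible element. Theorem \ref{main} is proved in Section 5.

\section{Networks}

Throughout, $p\ge5$ is a prime and $U$ is the zero framed unknot.

\subsection{Diagrams}
Let $\A$ be the completed $\Q_p$--algebra of Jacobi diagrams on an oriented circle, with components without legs allowed. A diagram is \emph{connected} if it is connected after the circle is removed. The Kontsevich integral $Z$ is defined using an even rational associator.

Vogel's algebra $\L$ consists of the totally antisymmetric combinations of connected diagrams with three legs \cite{Vo}. It is commutative, and it acts on connected diagrams by insertion at any trivalent vertex. The triangle is denoted by $t\in\L$. On an edge next to a vertex, every connected diagram with two legs acts as an element of $\L$, and a bubble acts as $2t$.

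\subsection{Local relations}
A \emph{pair} $(K,\G)$ consists of a framed oriented knot and a nonempty unoriented framed trivalent graph in its complement. We call $\G$ a \emph{network}; it may have circle components.

The Kontsevich integral extends to such graphs, a vertex being sent to the bare vertex up to powers of $Z(U)$ on its edges \cite{MO,CL,Da}. We then regard $\G$ as part of the Jacobi diagram, so that $Z(K\cup\G)\in\A$. For a tangle of network strands, the coproduct of $Z$ is the sum over all ways of dividing its components into two sets.

Let $\sigma$ be the positive crossing of two network strands, and let $\varphi$ be a full framing twist. Then $Z(\sigma)$ is the transposition times $e^{-\psi/2}$, where $\psi$ is minus the chord, and $\varphi$ acts as $e^t$. We allow power series over $\Z_p$ in $\sigma^2-1$ and $\varphi-1$. For instance, $Z$ sends
$$\Pi_\pm=\tfrac12\bigl(1\pm\sigma(\sigma^2)^{-1/2}\bigr)$$
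to the symmetrizer and antisymmetrizer $\pi_\pm$.

Let $\mathsf Y$ be a vertex, $\mathsf I$ the tangle in which two strands merge and split again, and $\mathsf U$ two adjacent cups. Let $\epsilon$ be an idempotent in the completed group ring of the braid group $B_3$ that lifts the sign idempotent of $\Z_p[S_3]$. Consider the relations
\begin{gather}
\sigma\mathsf Y=-\varphi^{-1/2}\mathsf Y,\tag{R1}\\
4(1+\sigma)\Pi_-=\pm\mathsf I,\tag{R2}\\
\epsilon\,(\sigma_2^2-1)\,\mathsf U=0.\tag{R3}
\end{gather}
The sign in (R2) is chosen so that the leading terms agree.

The integral $Z$ satisfies (R1), since $\psi$ acts on a vertex as $t$. By IHX, the two sides of (R2) are multiples of one diagram by units of the completion $\hat\L$. We multiply every vertex by a fixed unit with constant term $1$ so that (R2) holds. Finally, Lemma \ref{curv}(a) below shows that chords and permutations never produce a totally antisymmetric part from a tree with four legs. So $Z(\epsilon)$ raises the degree on the module they generate. Being idempotent, it vanishes there, which gives (R3).

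\subsection{The module $\cQ$}
A \emph{singular pair} may have double points, of types $KK$, $K\G$ and $\G\G$, and factors $\varphi-1$. Its \emph{degree} is the number of these plus half the number of vertices. It is \emph{connected} if $\G$ is connected once its $\G\G$ double points are identified. It is \emph{elementary} if it is connected and its knot is the nonsingular unknot $U$.

Let $\cQ$ be the completion of the $\Z_p$--span of connected singular pairs, modulo the closed submodule generated by (R1)--(R3) and
\begin{equation}
(J\#K,\G)=(K,\G)\qquad\text{for every framed knot }J.\tag{R4}
\end{equation}
Let $\cQ_n$ be its filtration by degree. The formula
$$\u(K,\G)=Z(K\cup\G)/Z(K)$$
defines a map $\cQ\to\A$ which sends $\cQ_n$ into $\A_{\ge n}$.

We also need a version $\cQ(V)$ for the solid torus $V$. There $K$ is homotopic to the core, and the core replaces $U$. In (R4), $J\#K$ is replaced by the satellite $J(K)$, for any knot $J\subset V$ homotopic to the core. Diagrams in $V$ carry a homotopy class.

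As usual \cite{BN}, the class of a singular pair in the associated graded module depends only on its chord diagram, called its \emph{symbol}. For connected $\G$, the STU relation extends this to Jacobi diagrams on the skeleton $K\sqcup\G$. Thus a connected diagram $D$ of degree $n$ gives a class in $\cQ_n/\cQ_{n+1}$ once a connected subgraph without univalent vertices is \emph{marked} as $\G$.

\begin{lem}\label{mark}
This class $\langle D\rangle$ does not depend on the marking. The same class is obtained from two disjoint marked subgraphs joined by a chord.
\end{lem}

\begin{proof}
The symbol of (R1) is the AS relation at a marked vertex. The symbol of (R2) expresses a marked edge as a chord minus a crossed chord. The symbol of (R3) says that the three ways of joining four ends by two strands and a chord satisfy IHX. Hence a chord with both ends on $\G$ may be marked without changing the class, and IHX holds for marked edges. This gives the last assertion.

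It remains to enlarge a marking to the largest possible one. If it is not the largest, there is an unmarked path which starts on $\G$ and ends on $\G$ or on itself. Slide the edges attached to the interior of this path onto $\G$, one at a time, starting with the nearest. If the path is unmarked, this uses STU. If it is marked, this uses IHX or the relation for a chord passing a vertex, and the formulas are the same. The path becomes a single chord, which may be marked.
\end{proof}

Let $\theta$ denote a full twist of a network edge around $U$. An elementary pair in $S^3$ is \emph{standard} if it has the form
$$(\theta_1-1)^{m_1}\cdots(\theta_g-1)^{m_g}(U,\G_0).$$
Here $\G_0$ is a knot with $g-1$ double points, disjoint from $U$. The twists $\theta_i$ take place in disjoint balls, on the $g$ edges of $\G_0$ outside a spanning tree. The degree is $g-1+\sum m_i$.

\begin{lem}\label{red}
Every element of $\cQ_n$ or $\cQ(V)_n$ is a convergent combination of elementary pairs of degree at least $n$. In $S^3$ these can be taken standard.
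\end{lem}

\begin{proof}
It suffices to work in the associated graded module, where we may assume that $\G$ is a connected graph. We use induction on the number of $KK$ chords, and then on the number of $K\G$ chords, which we call legs.

Interchanging a leg with an adjacent end of a $KK$ chord produces a tripod with one end on $\G$. Expanding it along $\G$ lowers the number of $KK$ chords. Interchanging two legs produces a connected diagram with fewer legs. So, modulo simpler diagrams, legs slide freely along $K$.

In $S^3$ we can thus collect the $KK$ chords in a connected summand. In $V$ we can replace each leg by the signed sum of legs on all strands in a meridian disc, because $K$ is homotopic to the core. The $KK$ chords then belong to a satellite pattern. In both cases the class vanishes by (R4) unless there are no $KK$ chords.

For the last assertion, mark a single cycle and expand onto it by STU. Modulo diagrams with fewer legs, the 4T relation moves the legs off a spanning tree of the resulting singular knot, and the legs can be grouped by edges.
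\end{proof}

\section{Branched covers}

Let $\Sigma$ be the $p$--fold cyclic cover of $S^3$ branched along $K$, and let $\tilde K$ be the branch knot. Put
$$\v(K,\G)=\sum_{\tilde\G}Z(\Sigma,\tilde K\cup\tilde\G)/Z(\Sigma,\tilde K).$$
The sum runs over the sections of the cover over $\G$. Here $Z$ is the LMO invariant of a graph in a rational homology sphere \cite{MO}, which can be computed by formal Gaussian integration \cite{BGRT}. The quotient does not depend on the framing of $\tilde K$.

\subsection{Continuity}

\begin{pro}\label{cont}
The map $\v$ extends to $\cQ$, continuously for the $p$--adic topology on each graded piece of $\A$.
\end{pro}

\begin{proof}
A ball disjoint from $K$ lifts to $p$ balls. The sum of $Z$ over all lifts of a tangle in that ball is the $p$--fold coproduct of its integral. Hence $\v$ respects (R1)--(R3). It respects (R4) by multiplicativity under connected sum.

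Fix a degree $j$. We show that the degree $j$ part of $\v$ tends to zero uniformly on singular pairs of growing degree. A $\G\G$ double point either lifts to a double point or contributes zero. So the numbers of such points, of vertices and of factors $\varphi-1$ may be assumed bounded in terms of $j$. The number of edges is then bounded as well. Two cases remain.

\emph{Many double points of type $KK$.} Suppose there are $m$ of them, and resolve all other double points. Choose crossing circles for these points and for crossing changes that unknot $K$. They form a $\pm1$--framed unlink $L$, each component having linking number zero with the resulting unknot $U$. Every resolution is obtained by surgery on a sublink $L_S$, where $S\subset\{1,\dots,m\}$. Its cover is obtained by surgery on the preimage of $L_S$ in $S^3$.

The linking matrix of this preimage, viewed over $\Z[\Z/p]$, is $e+W_S$. Here $e$ is diagonal with entries $\pm1$, and $W_S$ has entries in the augmentation ideal. The $p$--th power of that ideal is divisible by $p$. Therefore the inverse matrix is
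$$\sum_k(-eW_S)^ke,$$
and the $k$--th term is divisible by $p^{\lfloor k/p\rfloor}$. As a function of the indicator vector of $S$, that term is a polynomial of degree at most $k+1$.

The degree $j$ part of the Gaussian integral is a sum of products. Each has one coefficient of the Kontsevich integral of the lifted link, in degree at most $4j$, and at most $3j$ entries of the inverse matrix. These coefficients have bounded denominators, and they do not change when components not involved in them are deleted. The signature corrections cancel in $\v$.

It follows that the degree $j$ part of $\v$ has bounded denominators. Its alternating sum over $S$ has valuation at least $m/p-C(j)$.

\emph{Many double points of type $K\G$.} Some edge then carries a large number $m$ of them, and we resolve all others. Near this edge, the resolutions are obtained by pushing a point along $\gamma_1^{\varepsilon_1}\cdots\gamma_m^{\varepsilon_m}$, with $\varepsilon_i\in\{0,1\}$, in a disc punctured by $m$ strands of $K$. So we must evaluate a function on the free group $F=\langle\gamma_i\rangle$ at $\prod(\gamma_i-1)$.

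Let $F'\subset F$ be the normal subgroup of index $p$ given by the cover. Let $\mathfrak j$ be the kernel of $\Z[F]\to\Z[F/F']$. Then
$$\prod(\gamma_i-1)\in(p,\mathfrak j)^{\lfloor m/p\rfloor}.$$
Choose the surgery link $L$ away from the ball containing this edge. Elements of $F'$ change a lifted edge by detours in the complement of the lifted link. The Kontsevich integral in degree at most $4j$ vanishes on alternating sums over more than $8j$ independent detours, since a chord meets at most two of them \cite{Go2}. As the linking matrix is now fixed, the degree $j$ part of $\v$ vanishes on $\mathfrak j^{8j+1}$. The bound on denominators completes the proof.
\end{proof}

\subsection{Weights}
Let $\mathfrak g=\mathfrak{sl}_{p+1}$ with the trace form, so that $t=p+1$. Put $h=e^\hbar-1$. Let $\mathsf V$ be the Weyl lattice, over $\Z_p[[h]]$, in the adjoint representation of the quantum group. Its braiding, twist and duality maps are defined over this ring. The squared braiding and the twist are congruent to $1$ modulo $h$ \cite{Lu}.

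The weight system of $\mathfrak g$ turns an element of $\A$ into a central element $f$. By Drinfeld's theorem \cite{Dr}, $f$ acts on each $\mathsf V^{\otimes m}$ with scalars extended to $\Q_p[[h]]$. Call $f$ \emph{integral} if all these matrices have entries in $\Z_p[[h]]$. Give $p$ weight $p-1$ and $h$ weight $p$. Let $\wt f$ be the least weight of a matrix entry.

\begin{pro}\label{weight}
If $y\in\cQ_n$, then $\v(y)$ is integral and $\wt\v(y)\ge n$.
\end{pro}

\begin{proof}
By Lemma \ref{red} and Proposition \ref{cont}, we may take $y$ standard. The cover is then $S^3$.

Give $\theta-1$ weight $1$ and $u=\theta^p-1$ weight $p$. Every term in
$$(\theta-1)^p=u-\sum_{0<i<p}\binom pi(\theta-1)^i$$
has weight at least $p$. Hence
$$(\theta-1)^m=\sum_{a=0}^{p-1}\theta^aP_{m,a}(u),\qquad \wt P_{m,a}\ge m-(p-1).$$

Only one choice of the exponents $a_1,\dots,a_g$ makes the singular knot lift as a graph; all other contributions cancel. There are then $p$ isotopic lifts. Each of the $g-1$ double points contributes a factor $h$. So does each $u$, because $\theta^p$ lifts to $\theta\varphi^{1-p}$. The weight is therefore at least
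$$(p-1)+p(g-1)+\sum_i\bigl(m_i-(p-1)\bigr)=g-1+\sum_i m_i.\qedhere$$
\end{proof}

\section{A relation among Jacobi diagrams}

In this section we compute with $\L$--linear combinations of diagrams. Two of them are considered equal if their connected parts agree after gluing to any diagram with a trivalent vertex. We use the notation of a metric Lie algebra, with dual bases $e_i,e^i$ and summation over repeated indices.

\subsection{Tensors with four legs}
Let $H$ consist of the tensors $F(x_1,x_2;x_3,x_4)$ that are invariant under the Klein four group and have no totally antisymmetric part. Write $H=H_+\oplus H_-$ according to the symmetry in $x_1,x_2$. Elements of $H_+$ are self-adjoint operators on the symmetric square. Elements of $H_-$ are operators on the exterior square with the symmetries of a curvature tensor. We write
$$z=\psi\pi_+,\qquad \bz=2t-z,\qquad T=\psi\pi_-,\qquad I=\pi_-.$$
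The identity of the symmetric square is denoted by $1$, and $E=\langle x_1,x_2\rangle\langle x_3,x_4\rangle$. Thus $\bz E=0$.

Let $s$ interchange $x_2$ and $x_3$. For $F\in H_+$ put
$$\r F=\pi_+sF,\qquad [F]=\pi_-sF.$$
The operator $\r$ is $1$ on totally symmetric tensors. Its other eigenvalue is $-1/2$, and we say that the corresponding tensors are of \emph{curvature type}. The map $F\mapsto[F]$ kills the former and sends the latter isomorphically onto $H_-$. For $R\in H_-$ we have $\pi_-sR=R/2$. Directly from the definitions,
$$\r z=-\tfrac12z,\quad [z]=\tfrac32T,\quad \r1=\tfrac12(E+1),\quad [1]=-\tfrac12I,\quad \r E=1,\quad [E]=I.$$

By Lemma \ref{curv}(a) below, joining the first two legs of $R\in H_-$ gives a multiple $\lambda(R)\in\L$ of the vertex. Thus $\psi R=\lambda(R)T$. We put
$$\ell(F)=\lambda([F]),\quad W=z^2-\tfrac13tz,\quad \ell_0=\ell(zW),\quad \omega=\ell_0-\tfrac{10}3t^3.$$

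\begin{pro}\label{rel}
For every $R\in H_-$ there are $a,b\in\L$ such that
$$t^5\omega^2(\omega R-aT-bI)$$
vanishes whenever its four legs are glued to a connected diagram.
\end{pro}

\begin{lem}\label{curv}
Let $R\in H_-$.

(a) We have $R(a,b;[a,b],c)=0$, and joining the first two legs of $R$ gives a totally antisymmetric tensor.

(b) Put $R^+=\pi_+sR$. For symmetric operators $A,B$,
$$R\bigl([\psi A,B]-[A,\psi B]\bigr)=2\bigl([R^+A,\psi B]-[\psi A,R^+B]\bigr).$$
\end{lem}

\begin{proof}
Put $m=[a,b]$, and write $xy$ for $[x,y]$.

(a) Subtract the $b$--invariance of $R(a,b;a,c)$ from the $a$--invariance of $R(a,b;b,c)$. The terms containing $ac$ and $bc$ cancel, by the $c$--invariance of $R(a,b;a,b)$. The Bianchi identity turns what remains into $3R(a,b;m,c)=0$.

Now contract the two copies of $b$. The Bianchi identity gives
$$R(e_i,e^ia;a,c)=2R(a,e_i;ae^i,c)=0,$$
which is the second assertion.

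(b) Take $A=a\otimes a$ and $B=b\otimes b$, so that $\psi A=\operatorname{ad}_a^2$. Pair the identity with $c\otimes d$ and divide by $2$. It becomes
\begin{multline*}
R(a,b;mc,d)+R(a,b;c,md)\\
=R(a,c;a,b(bd))-R(a,b(bc);a,d)+(a\leftrightarrow b).
\end{multline*}
Let $\beta,\gamma,\alpha_1,\alpha_2,\alpha_3$ be the alternating sums over $a\leftrightarrow b$ and $c\leftrightarrow d$, with $m$ held fixed, of
\begin{gather*}
R(a,b;c,md),\quad R(a,mb;c,d),\\
R(m,c;a,bd),\quad R(a,c;m,bd),\quad R(m,a;c,bd).
\end{gather*}
The left side is $\beta/2$. By invariance under $b$ and $a$, the right side is $\alpha_1+\alpha_2$.

The $m$--invariance of $R(a,b;c,d)$ gives $\gamma=-\beta$. The $b$--invariance of $R(m,a;c,d)$ gives $\gamma+2\alpha_3=0$. The $d$--invariance of $R(m,c;a,b)$, together with (a), gives $\beta=2\alpha_1$. The Bianchi identity gives $\alpha_2=\alpha_1-\alpha_3=0$. So both sides equal $\beta/2$.
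\end{proof}

Let $\psi_{ij}$ act on legs $i$ and $j$. Invariance gives $\psi_{12}+\psi_{13}+\psi_{23}=2t$ on $H$. For $F\in H_+$ this reads $2\r z\r F=\bz F-\ell(F)z$. Since $\r^{-1}=2\r-1$, we obtain
\begin{equation}\label{rot}
\r(\bz F)=z\r F+\tfrac12\bz F-\ell(F)z.
\end{equation}
The following are immediate consequences.
\begin{itemize}
\item[(i)] The tensor $W$ is totally symmetric. If $S$ is totally symmetric, then $\r(zS)=\bz S/2$, and $z\bz S-\frac23\ell(zS)z$ is totally symmetric.
\item[(ii)] If $Y$ is of curvature type, then $\r(zY)=-\bz Y+\ell(Y)z$, and $(3z-4t)Y+2\ell(Y)z$ is totally symmetric.
\item[(iii)] If in addition $\ell(Y)=0$, then $\ell(zY)=0$ and $z\bz Y$ is of curvature type.
\end{itemize}
The tensor $Y_0=z+t-tE$ is of curvature type, and $\ell(Y_0)=0$.

\begin{lem}\label{cubic}
Let $Y$ be of curvature type with $\ell(Y)=0$, and put $\mu(Y)=-\ell(z\bz Y)$. Then
$$t\,z\bz\bigl(\omega Y-\mu(Y)Y_0\bigr)=0.$$
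\end{lem}

\begin{proof}
For $F,G\in H_+$ put $(F*G)(x\otimes y)=F(x\otimes e_i)\,G(e^i\otimes y)$, the product being that of operators. Then $s(F*G)=sF\circ sG$. Let $J(F,G)=J(G,F)$ be the component of $F*G$ in $H_-$. From \eqref{rot},
$$J(z,F)=\tfrac12[\bz F].$$
If $S$ is totally symmetric and one of $S,F$ is a polynomial in $z$, then $J(S,F)=[S\,\r F]$.

Apply Lemma \ref{curv}(b) with $A=F(x\otimes e_i)$, $B=G(e^i\otimes y)$ and $R^+=Y$. It shows that if $zF*G-F*zG$ lies in $H_+$, then
\begin{equation}\label{J}
J(YF,zG)=J(zF,YG).
\end{equation}
This implication holds for every $Y$ of curvature type. In the two cases below, $zF*G$ and $F*zG$ lie in $H$, since $[1]$, $[z]$ and $[z^2]$ are multiples of $I$ or $T$. So it is enough to check that $J(zF,G)=J(F,zG)$.

For $F=1$ and $G=W$, both sides are $-\frac12[zW]$. Hence $J(Y,zW)=\frac12[\bz WY]$ for $Y$ of curvature type. By (i), the same formula holds for totally symmetric $Y$, and so on all of $H_+$.

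For $F=z$ and $G=zW$, both sides are therefore $\frac12[z^2\bz W]$. So \eqref{J} gives
$$J(zY,z^2W)=J(z^2,zWY).$$
Put $Y'=z\bz Y$. Write $z^2W=2t\,zW-S-\frac23\ell_0z$ with $S$ totally symmetric. By (ii), the left side equals $[((t+\bz)W-\ell_0)Y']$. On the right, write $z^2=W+tz/3$ and use \eqref{rot} twice. Modulo $\L T$ this gives $\frac12[(z-3t)WY']$. Thus
$$\bigl[\bigl(\tfrac32(3t-z)W-\ell_0\bigr)Y'\bigr]\in\L T.$$
Now
$$\tfrac32(3t-z)W=\tfrac12\bigl(z\bz+\tfrac53t^2\bigr)(3z-4t)+\tfrac{10}3t^3.$$
Applying (ii) to $Y'$ and then (i), we get $\omega[Y']+\ell(Y')[z^2\bz]\in\L T$.

So the tensor $z\bz(\omega Y-\mu(Y)Y_0)$ is of curvature type and its image in $H_-$ is a multiple of $T$. It therefore equals $\nu z$ for some $\nu\in\L$. Evaluating on the Casimir element gives $2t\nu=0$.
\end{proof}

Apply the lemma to $Y=(3z-2t)W+2\ell_0(1-E)$. The polynomial part of $Y$ takes the value $2\omega$ at $z=-t$. We obtain a polynomial $q\in\L[z]$ with
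\begin{equation}\label{q}
q(\psi)\pi_+=0,\qquad q(-t)=-6t^3\omega^2.
\end{equation}

\subsection{Proof of Proposition \ref{rel}}
After subtracting a multiple of $I$, we may write $R=[Y]$ with $Y$ as in Lemma \ref{cubic}. Put
$$Y''=\omega Y-\mu(Y)Y_0,\qquad \Delta=t\,zY''.$$
Then $\bz\Delta=0$ and $\ell(\Delta)=0$. By (ii), $2t^2Y''=\Delta-\r\Delta$. So it suffices to show that $t^3\omega^2\Delta$ vanishes when glued to a connected diagram.

By \eqref{rot} we have $z\r\Delta=0$, and also $\psi[\Delta]=0$. Hence $\psi_{ij}\Delta=0$ for $i\in\{1,2\}$ and $j\in\{3,4\}$.

Let $D$ be the sum of the two tensors obtained by attaching a fifth leg to leg $1$ or to leg $2$ of $\Delta$. By invariance, it is minus the same sum for legs $3$ and $4$. Joining legs $4,5$ or legs $2,3$ of $D$ at a vertex gives zero, since each resulting term contains some $\psi_{ij}\Delta$ as above, or $\ell(\Delta)$.

Let $d_3$ be the part of $D$ antisymmetric in legs $4,5$. Then $\psi_{45}d_3=0$. Comparing the Casimir operators on legs $1,2,3$ and on legs $4,5$ gives
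$$(\psi_{12}+\psi_{13}+\psi_{23})d_3=t\,d_3,\qquad \psi_{12}d_3=2t\,d_3.$$
Put $d_1=s_{13}d_3$ and $d_2=s_{23}d_3$, where $s_{ij}$ interchanges two legs. The tensor $u=\psi_{23}d_3$ is symmetric in legs $2,3$ and satisfies $u+s_{12}u=-t\,d_3$. These two conditions determine it:
$$u=\tfrac t2(d_1-d_2-d_3).$$
Consequently $d_2+d_3-\frac13d_1$ is symmetric in legs $2,3$, and $\psi_{23}$ acts on it as $-t$. By \eqref{q} it is killed by $t^3\omega^2$. Its permutations span the $d_i$, so $t^3\omega^2d_3=0$.

Thus $t^3\omega^2D$ is totally symmetric in legs $3,4,5$. But it is a sum of two terms, each antisymmetric in two of these legs. Hence $t^3\omega^2D=0$.

This says that legs $1,2$ of $t^3\omega^2\Delta$, viewed as an operator on an edge, slide past any trivalent vertex. In a connected diagram, slide them along a path until one of them meets leg $3$ at a vertex. The result is a multiple of $\ell(\Delta)=0$. \hfill$\Box$

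\medskip
We shall also need a supply of multiples of $\omega$. Put $m=z\bz(z+t)=z\bz Y_0$, and let $\mathfrak a\subset\L$ be the ideal generated by all $\ell(z^km)$.

\begin{lem}\label{ideal}
We have $t\mathfrak a^2\subset\omega\L$. If chords and permutations are applied to $m$ and two legs are then joined, the result is a vertex times an element of $\mathfrak a$.
\end{lem}

\begin{proof}
Let $\mathfrak b$ be the ideal generated by all $\mu(Y)$. Lemma \ref{cubic} gives $t\mathfrak b\mathfrak a\subset\omega\L$. By (iii) and induction, $(z\bz)^kY_0$ is congruent modulo $\mathfrak b$ to a tensor of curvature type killed by $\ell$. Hence $\ell$ sends both $(z\bz)^kY_0$ and $z(z\bz)^kY_0$ into $\mathfrak b$. So $\mathfrak a\subset\mathfrak b$.

By \eqref{rot}, the module $M=\L[z]m+\mathfrak a\,z\L[z]$ is stable under $\r$. Thus $M\oplus[M]$ is stable under chords and permutations, and $\ell(M)\subset\mathfrak a$.
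\end{proof}

\section{An invisible network}

\subsection{Construction}
Let $C$ be the Casimir element of $\mathfrak g$.

\begin{pro}\label{y}
There is a convergent combination $y$ of elementary pairs such that $\u(y)=0$ and, under the weight system of $\mathfrak g$,
$$\v(y)=p\,h^{a_0}(c_1C+c_2)+O(h^{a_0+1}).$$
Here $a_0$ is an integer, $c_1\in\Z_p^\times$ and $c_2$ is a scalar.
\end{pro}

\begin{proof}
For $j=0,1,3$ consider the tangles with four ends
$$A_j=\Pi_-\sigma_2(\sigma_2^2-1)^j\,\mathsf U,$$
where $\Pi_-$ acts on the first two ends. Their integrals lie in the completion of $H_-$. Their leading terms are $I$, $T$ and $[z^3]-t^2T/2$.

Next take
$$(\sigma_2^2-1)(\sigma_2^2-\varphi)(\varphi^2\sigma_2^2-1)\,\Pi_+\mathsf U,$$
with $\Pi_+$ on the middle two ends, and join its first two ends at a vertex. By Lemma \ref{ideal}, the integral of the resulting tangle is a vertex times a series $\tilde\omega$ with terms in $\mathfrak a$. Its leading term is $\pm\ell(m)=\mp\omega$.

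We build a network with three slots, starting from a theta graph.
\begin{itemize}
\item The first slot interrupts two edges. Ends $1,3$ belong to one of them and ends $2,4$ to the other.
\item At one vertex we insert the second slot, with ends $1,2$ joined.
\item At another vertex we insert the third slot. We add two rungs between ends $1,3$, and then join ends $1,2$.
\item We insert ten bubbles and ten copies of the tangle for $\tilde\omega$.
\end{itemize}
Beforehand, we replace vertices by triangles often enough that the graph stays connected when all three slots are deleted.

Embed the graph in a ball away from $U$, with two modifications. The first edge travels once around $U$ before the first slot, and returns the same way after it. The third edge of the theta graph carries $(\theta^p-1)^2$. Let $y$ be the alternating sum over the six ways of filling the slots with $A_0,A_1,A_3$.

Every term of $\u(y)$ contains the factor $t^{10}\tilde\omega^{10}$, which is divisible by $t^5\omega^5$ by Lemma \ref{ideal}. By Proposition \ref{rel}, each $\omega Z(A_j)$ may then be replaced by a combination of $I$ and $T$. An alternating trilinear expression in two elements is zero. So $\u(y)=0$.

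In the cover, the graph without the slots has $p$ isotopic lifts. All four ends of the second slot lie in one sheet, and likewise for the third. In the first slot, ends $1,3$ and ends $2,4$ lie in different sheets. There $A_1$ and $A_3$ contribute zero, because of the factor $\sigma_2^2-1$. The tangle $A_0$ contributes one half of two separate strands.

Put $N=p+1$. For $\mathfrak g$, the operator $z$ has eigenvalues $2,-2,N$ on the complement of the Casimir element. Therefore
$$z^3=Nz^2+4z-4N(1-E),\qquad \omega=-3N(N^2-4),$$
and $[z^3]$ is $6NI$ plus a multiple of $T$. The second slot evaluates to $\lambda$. Let $\lambda'$ be the evaluation of the third. Since $\psi(tI-T)=0$, we have $\lambda'(tI-T)=-\frac12\ell(z^2Y_0)=-\omega/2$. So the two remaining fillings contribute
$$\pm6N\lambda'(tI-T)=\mp3N\omega.$$
The third edge lifts to an edge with two legs on $\tilde U$, up to framing terms. With the theta graph this gives $4t^2C$ plus a scalar. All other factors are powers of $2$, $t$ and $\omega$, which are $p$--adic units.
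\end{proof}

\subsection{Satellites}
Let $A$ be a knot or a pair in $V$, and let $\delta$ be a knot or a pair in $S^3$. Form $A(\delta)$ by using $V$ as a thin neighborhood of the knot of $\delta$. By the cabling formula \cite{LM}, there is a linear operator on $\A$, also denoted by $A$, that takes $Z(\delta)/Z(U)$ to $Z(A(\delta))/Z(U)$. A singular $A$ of degree $e$ raises the degree by at least $e$.

For an elementary pair $N$ in $V$, put
$$\hat N(\delta)=N(\delta)-\delta\#N(U).$$
For a connected diagram $D$, let $N\cdot D$ be the signed sum of the diagrams obtained by distributing the legs of $D$ over all strands of $N$ in a meridian disc, with at least one leg on the network.

\begin{lem}\label{sat}
Let $N$ have degree $e$.

(a) If $\delta$ is elementary of degree $n$ with symbol $D$, then $\hat N(\delta)\in\cQ_{n+e}$ has class $\langle N\cdot D\rangle$, and $\u(\hat N(\delta))=\hat N\u(\delta)$.

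(b) If $\xi\in F_n$, with zero framings and $n\ge2$, then $N(\xi)\in\cQ_{n+e}$. If the symbol of $\xi$ is a connected diagram $D$, its class is again $\langle N\cdot D\rangle$.
\end{lem}

\begin{proof}
A crossing change of the knot becomes a sequence of crossing changes of all strands in a meridian disc. Expanding gives the stated terms, and one further term in which no leg is moved to the network.

In (a), that term differs from $\delta\#N(U)$ by crossing changes between the two networks. These give connected pairs of higher degree. In (b), it is a connected sum modulo higher degree, and vanishes by (R4). Passing to zero framing does not change the symbol of a connected diagram of degree at least two. The two classes agree by Lemma \ref{mark}.
\end{proof}

From now on, $d=2p-1$. Let $N_0$ be the core of $V$ together with a parallel network circle, and put
$$N_*=(\theta-1)^dN_0,\qquad \Xi=\hat N_*.$$
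The symbol of $N_*$ is a wheel with $d$ legs whose rim goes once around $V$.

\begin{pro}\label{tau}
There are an integer $b_0$ and combinations $\tau_a$ of connected diagrams of degree $b_0+ad$, for $a\ge0$, with the following properties.

(a) $\tau_{a+1}=N_*\cdot\tau_a$.

(b) $\langle\tau_a\rangle\ne0$.

(c) $\tau_a$ is the symbol of a combination $y_a$ of elementary pairs with $\u(y_a)=0$.
\end{pro}

\begin{proof}
Apply $\Xi$ repeatedly to $y$, each time rewriting the result in terms of elementary pairs. By Lemma \ref{sat}, we may take the new symbol to be $N_*$ applied to the old one. Whenever its class vanishes, we rewrite the element in higher degree. Each step preserves $\u=0$ and raises the degree by at least $d$.

We follow the value of $\v$. Among the circles $\theta^kN_0$ with $0\le k\le d$, only those with $k=0$ and $k=p$ lift, each in $p$ isotopic ways. Hence $\v(\Xi\delta)=p\,\cW\v(\delta)$ for elementary $\delta$. Here $\cW f$ acts on a module $X$ as the partial quantum trace over $\mathsf V$ of
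$$\Bigl(\tbinom{2p-1}{p}\,\theta\varphi^{1-p}-1\Bigr)\bigl(f_{X\otimes\mathsf V}-f_X\otimes1\bigr).$$
The binomial coefficient is $1$ modulo $p^2$. So $\cW$ kills scalars and raises the weight by at least $p$.

The element $c=2(\varphi-1)/h$ is integral and congruent to $C$ modulo $h$. The trace over $\mathfrak g$ of a chord is zero, and that of two parallel chords is $2tC$. Therefore
$$\cW c=4t\,h\,c+\text{a scalar}+\text{terms of weight greater than }p.$$
By Propositions \ref{weight} and \ref{y}, after $a$ steps $\v$ is a unit times $p^{a+1}h^{a_0+a}c$, up to a scalar and terms of higher weight. Comparing its actions on $\mathsf V^{\otimes0}$ and $\mathsf V$, we see that its weight is at most $(p-1)+pa_0+ad$.

By Proposition \ref{weight}, the degree obeys the same bound. So it rises by more than $d$ only finitely often. Discard the initial steps.
\end{proof}

\section{Proof of Theorem \ref{main}}

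Fix a large integer $k$. All computations below are made modulo degrees greater than $100pk$. Put $L_n=\u(\cQ_n)$. Let $\I_e$ be the closed $\Z_p$--span of the operators $\hat N$ on $\A$, where $N$ is an elementary pair in $V$ of degree at least $e$. By Lemmas \ref{red} and \ref{sat}, $\I_eL_n\subset L_{n+e}$.

\subsection{Replacing the network by a knot}
We use the following fact from clasper theory \cite{Ha1,CT}. Surgery on a graph clasper of degree $n$, modeled on a connected diagram $D$, changes a knot by an element of filtration $n$ with symbol $\pm D$. Either sign can be realized.

Perform such a surgery on the core of $V$, with $D$ the symbol of $N_*$. Then tie in a local knot to obtain a zero framed pattern $P$ with $P(U)$ trivial in $G_{100pk}$. Put $\Theta=P-1$. It has degree $d$ and the same symbol as $\Xi$, except that the wheel is unmarked. In particular, $\Theta-\Xi$ raises the degree on $\A$ by at least $d+1$.

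\begin{lem}\label{comm}
(a) $(\Theta-\Xi)L_n\subset L_{n+d+1}$.

(b) For $N\in\I_e$, put $N'=P^{-1}NP$. Then
$$N'-N\in\I_{e+d},\qquad N'-N-[N,\Xi]\in\I_{e+d+1}.$$
\end{lem}

\begin{proof}
(a) For elementary $\delta$ of degree $n$, the elements $\Theta(\delta)$ and $\Xi(\delta)$ of $\cQ_{n+d}$ have symbols that differ only in their markings. Apply Lemma \ref{mark}.

(b) Send a pair $(J,\G)$ in $V$ to the operator $J^{-1}\circ(J,\G)$. This respects (R1)--(R4), so it is defined on $\cQ(V)$. It takes $N\circ P$ to $N'$.

By (R4), $N\circ P-N$ equals $N\circ\Theta-\Theta\circ N$ in $\cQ(V)$. This element has filtration $e+d$. To find its symbol, put the legs of the two factors in disjoint intervals of the core. The terms in which no leg of one factor is moved to the other cancel. The remaining terms are connected diagrams.

The same expansion applies to $N\circ\Xi-\Xi\circ N$. There the two disconnected terms differ by crossing changes between the networks, and so by connected pairs of higher degree. By Lemma \ref{mark}, the two commutators have the same class in $\cQ(V)_{e+d}/\cQ(V)_{e+d+1}$.

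Now apply Lemma \ref{red}. All operators in the statement kill $1\in\A$, so the elementary pairs that it produces may be replaced by their hatted versions.
\end{proof}

Let $\M_n$ be the free $\Z_p$--module on knots that are trivial in $G_{n-1}$. For such a knot put
$$\u(K)=\log\bigl(Z(K)/Z(U)\bigr).$$
Modulo degree $2n$, this equals $Z(K)/Z(U)-1$. The \emph{symbol} of $\sum c_iK_i\in\M_n$ is that of $\sum c_i(K_i-U)$. Every connected diagram with legs and of degree $n\ge2$ occurs as a symbol.

Let $\Theta K$ be a knot representing the difference of $P(K)$ and $K$ in $G_{100pk}$. Since $(P-1)(K-U)\in F_{n+d}$, this defines a map $\Theta\colon\M_n\to\M_{n+d}$. It sends a connected symbol $D$ to $N_*\cdot D$, and
\begin{equation}\label{lin}
\u(\Theta x)\equiv\Theta\u(x)\pmod{\A_{\ge2n+d}}.
\end{equation}

\subsection{Gaining one degree at a time}
For $b\ge k$ and $0\le i\le k$, let $\T(b,i)$ be the set of $\xi\in\A_{\ge b}$ such that
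$$N\xi\in L_{b+e+i}+\A_{\ge b+e+k}\qquad\text{for all $e$ and all }N\in\I_e.$$
It contains $L_{b+i}$ and $\A_{\ge b+k}$.

\begin{lem}\label{gain}
Let $i<k$.

(a) Every element of $L_{b+i}$ is congruent modulo $\T(b,i+1)$ to $\u(x)$ for some $x\in\M_{b+i}$. If it is $\u(\delta)$, with $\delta$ a combination of elementary pairs of degree at least $b+i$, we may take any $x$ whose symbol is the part of the symbol of $\delta$ that has legs.

(b) $(\Theta-\Xi)\T(b,i)\subset\T(b+d,i+1)$.

(c) $\Theta\,\T(b,k)\subset\T(b+d,k)$.
\end{lem}

\begin{proof}
(a) Let $N$ be an elementary pair of degree $e$. For a knot $K$ in $\M_{b+i}$,
$$\hat N\u(K)\equiv\u\bigl(N(K-U)\bigr)\pmod{\A_{\ge2b+e}}.$$
Since $b\ge k$, the assertion follows from the two parts of Lemma \ref{sat}. Diagrams without legs satisfy $N\cdot D=0$ and may be omitted.

(b) For $N\in\I_e$ we have the identity
$$N(\Theta-\Xi)=(\Theta-\Xi)N+\Theta(N'-N)+\bigl(N'-N-[N,\Xi]\bigr).$$
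By Lemma \ref{comm}, each summand sends $\T(b,i)$ into $L_{b+e+d+i+1}+\A_{\ge b+e+d+k}$.

(c) Use $N\Theta=\Theta N'+(N'-N)$.
\end{proof}

Choose $a\ge1$ so that $b=b_0+ad$ satisfies $k\le b<k+d$. Choose $x\in\M_b$ with symbol $\tau_a$. Since $\u(y_a)=0$, Lemma \ref{gain}(a) gives $\u(x)\in\T(b,1)$.

\emph{First stage.} Suppose that $x\in\M_{b'}$ and $\u(x)\in\T(b',i)$, with $1\le i<k$. Then
$$\Xi\u(x)\in L_{b'+d+i}+\A_{\ge b'+d+k}.$$
By \eqref{lin} and Lemma \ref{gain}, there is $x'\in\M_{b'+d+i}$ such that
$$\u(\Theta x)\equiv\Xi\u(x)\equiv\u(x')\pmod{\T(b'+d,i+1)}.$$
Replace $x$ by $\Theta x-x'$. As $i\ge1$, this replaces the symbol $\tau_j$ by $\tau_{j+1}$. After $k-1$ steps we have $\u(x)\in\T(b',k)$.

\emph{Second stage.} Suppose that $\u(x)\in\T(b',k)$ and $\u(x)\in\A_{\ge b'+i}$, with $i<k$. Then $\Xi\u(x)\in\A_{\ge b'+d+k}$. Since $\Theta-\Xi$ raises the degree by at least $d+1$, we get
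$$\u(\Theta x)\in\A_{\ge b'+d+i+1}.$$
By Lemma \ref{gain}(c), also $\u(\Theta x)\in\T(b'+d,k)$. We repeat this step $k$ times.

We end with an element $x\in\M_{n_0}$, where $n_0=b+(2k-1)d$, such that $\u(x)\in\A_{\ge n_0+k}$. Its symbol is $\tau_{a+2k-1}$.

Write $x=\sum c_iK_i$. The class of $\sum c_i(K_i-U)$ in $(F_{n_0}/F_{n_0+1})\otimes\Z_p$ is not zero. Indeed, by Lemma \ref{sat}(b), $N_*$ sends it to $\langle\tau_{a+2k}\rangle$, which is nonzero by Proposition \ref{tau}. Hence $x\ne0$ in $G_{n_0}\otimes\Z_p$.

On the other hand, the Kontsevich integral is injective on $G_m\otimes\Q$ for every $m$. So the class of $x$ in $G_{n_0+k-1}\otimes\Z_p$ is torsion. It is therefore represented by a knot $K$ of $p$--power order in $G_{n_0+k-1}$. This knot has the same rational invariants as the unknot through degree $n_0+k-1$. It is nontrivial in $G_{n_0}$, so a homomorphism from $G_{n_0}$ to a cyclic $p$--group detects it.

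Finally, $n_0=(4p-1)k+O(p)$. Given a large $n$, take the largest $k$ with $n_0\le n$. Then
$$n_0+k-1=\frac{4p}{4p-1}\,n+O(p)>\Bigl(1+\frac1{4p}\Bigr)n.$$
This proves Theorem \ref{main}. \hfill$\Box$

\medskip\noindent
{\bf Proof of Corollary \ref{cor}.} The bound on $r(n)$ is the case $p=5$ of Theorem \ref{main}. For any $p\ge5$, the class of $K-U$ in $F_{n_0}/F_{n_0+1}$ is nonzero and has $p$--power order, and $n_0$ can be arbitrarily large. \hfill$\Box$

\end{document}
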